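\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Ofun}{\mathcal{O}}
\newcommand{\Ser}{\mathcal{S}}
\DeclareMathOperator{\Spec}{\mathsf{Spec}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dec}{\mathsf{dec}}

\title{{\bf Affineness of Schemes of Finite Presentation\\ is Undecidable}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
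\noindent
We show that no algorithm decides whether a scheme of finite
presentation is affine. This holds over the integers and over every
field, already for smooth quasi-affine schemes of one fixed dimension
that are a union of two affine opens. The main result associates to
each Turing machine a compact open $D(f,g)$ of a finitely presented
ring, which is affine exactly if the machine halts from every
configuration.
\end{abstract}

\section{Introduction}

Scheme theory is built on the distinction between affine schemes and
the schemes obtained by gluing them. On an affine scheme, questions
about functions and quasi-coherent sheaves become questions of
commutative algebra, and in the finitely presented case many of these
can be handed to a computer. Whether a given scheme is affine is thus
among the first things one would like to know about it.

This question fits naturally into constructive algebraic geometry.
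Building on the ringed lattices of Coquand, Lombardi and Schuster
\cite{CLS}, Zeuner \cite{Zeuner} gives two constructive definitions of
quasi-compact and quasi-separated schemes and proves them equivalent.
He calls a scheme affine if the canonical map to the spectrum of its
global sections is an isomorphism, and shows that the compact open
$D(x,y)$ of the plane fails this condition. He also singles out the
schemes of finite presentation, which can be specified by finite data,
and closes by asking what the constructive theory can contribute to
computational problems. In this paper we consider the computational
problem posed by the definition of affine scheme itself: \emph{Is
there an algorithm that takes a scheme of finite presentation and
decides whether it is affine?}

There are reasons to hope for one. By Serre's criterion, a quasi-affine
variety is affine exactly if the higher cohomology of its structure
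sheaf vanishes. For open subsets of affine space in characteristic
zero, Walther \cite{Walther} gives an algorithm that computes this
cohomology. Derksen and Kemper \cite{DerksenKemper} show how to compute
with the ring of functions of an irreducible quasi-affine variety,
although it need not be finitely generated. Moreover, it is easy to
confirm by a search that an affine input is affine. What is missing is
a way to recognize the other inputs. This problem also appears in
Hochster's theory of solid closure \cite{Hochster}, which in dimension
two is a question about the affineness of certain torsors
\cite{BrennerProj}. Brenner points out that no general method is
available even for those \cite{BrennerForcing}. Other problems about
varieties are known to be undecidable,\footnote{See \cite{PoonenSampler}
for a survey.} but as far as we know the decidability of affineness has
been open.

Our main result is that there is no such algorithm. From a Turing
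machine $M$ we compute a finitely presented ring $B$ and $f,g\in B$,
such that $U=D(f,g)$ is a bundle of affine spaces over
$(\Aff^2\setminus\{0\})\times\Aff^{m}$. Neither $m$ nor the dimension
of $U$ depends on $M$. If $M$ halts from every configuration, then $U$
is affine. Otherwise $U$ is not affine over any field. Undecidability
then follows from a theorem of Hooper \cite{Hooper}. In algebraic
terms, no algorithm decides whether two elements of a finitely
presented $\Q$-algebra satisfy
\begin{align*}
  (fg)^N\in\langle f^{N+1},g^{N+1}\rangle\quad\text{for some }N.
\end{align*}

The obstacle is that an infinite computation has to be stored in
finitely many equations, in a way that affineness can detect. We
describe a computation by polynomial recurrences indexed by $t\in\Z$
and sum each sequence over the residue classes of $t$ modulo $12$, with
rapidly decreasing weights. This imitates the construction of functions
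on a cusp singularity \cite{Hirzebruch}. The sums satisfy finitely many
ideal membership conditions, and we impose these using Hochster's
forcing algebras. For the converse we study the valuations that witness
non-affineness. A single valuation sees only one step of the
recurrences, and only approximately. An algebraic version of Rossi's
local maximum modulus principle \cite{Rossi} lets us nevertheless
recover an exact infinite computation.

Since our subject is the non-existence of algorithms, we reason
classically and use set-theoretic notation. The paper is organized as
follows:
\begin{itemize}
\item In Section~\ref{sec:background} we recall criteria for affineness
  and translate Turing machines into families of affine maps.
\item In Section~\ref{sec:max} we introduce the valuations that
  obstruct affineness and prove the maximum principle.
\item In Section~\ref{sec:scheme} we construct the scheme of a Turing
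  machine.
\item In Section~\ref{sec:immortal} we show that an infinite
  computation prevents this scheme from being affine.
\item In Section~\ref{sec:mortal} we prove the converse.
\item In Section~\ref{sec:main} we state the main theorem and its
  consequences for computational and constructive algebraic geometry.
\end{itemize}

\section{Background}\label{sec:background}

We assume the basic theory of schemes and their cohomology, as in
chapters II and III of \cite{Hartshorne}, and some valuation theory.
All rings are commutative and valuations are written additively.

\subsection{Affineness of compact opens}

For $f_1,\dots,f_n\in B$ we write $U=D(f_1,\dots,f_n)$ for the union of
the basic opens $D(f_i)\subseteq\Spec(B)$. The scheme $U$ is affine if
and only if the $f_i$ generate the unit ideal of $\Ofun(U)$
\cite[Ex.\ II.2.17]{Hartshorne}. For two generators this has the
following well-known reformulations.

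\begin{lemma}\label{lem:criteria}
  For $U=D(f,g)\subseteq\Spec(B)$ the following are equivalent:
  \begin{enumerate}
  \item $U$ is affine.
  \item $H^1(U,\Ofun)=0$.
  \item $(fg)^N\in\langle f^{N+1},g^{N+1}\rangle$ in $B$ for some $N\geq0$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Clearly (1) implies (2). Given (2), the \v{C}ech cocycle $1/fg$ is
  of the form $c/f^m+d/g^m$, and multiplying by a large power of $fg$
  gives (3). Finally, let $(fg)^N=cf^{N+1}+dg^{N+1}$. Then
  \begin{align*}
    h=\frac{c}{g^N}=\frac{f^N-dg}{f^{N+1}},\qquad
    h'=\frac{d}{f^N}=\frac{g^N-cf}{g^{N+1}}
  \end{align*}
  define elements of $\Ofun(U)$ with $fh+gh'=1$.
\end{proof}

\subsection{Turing machines and affine maps}

A \emph{configuration} of a Turing machine consists of a state, a head
position and an arbitrary inscription of the two-sided infinite tape.
The machine is \emph{mortal} if it halts when started in any
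configuration, and \emph{immortal} otherwise.

\begin{theorem}[Hooper \cite{Hooper}]\label{thm:hooper}
  No algorithm decides whether a Turing machine is mortal.
\end{theorem}

Viewed from the head, the configurations form a compact space and the
step map is continuous on a clopen subset. An immortal machine
therefore has a run indexed by all of $\Z$.

Simulating a tape by affine maps is a standard technique \cite{Moore},
and it is combined with Hooper's theorem in \cite{BBKPT}. We need a
version with a fixed number of maps and some tolerance for errors.
Let $I=[-\frac14,\frac54]$ and call the elements of $\{0,1\}^5$
\emph{letters}. Given a map $F_\ell:\R^7\to\R^7$ for each letter, an
\emph{orbit} is a sequence of points with $c[t+1]=F_{\ell[t]}(c[t])$
for suitable letters $\ell[t]$.

\begin{proposition}\label{prop:maps}
  From a Turing machine $M$ one can compute affine maps
  $F_\ell:\R^7\to\R^7$ with rational coefficients such that:
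  \begin{enumerate}
  \item If $M$ is immortal, there is an orbit in $[0,1]^7$ indexed by $\Z$.
  \item If there is an orbit in $I^7$ indexed by $\mathbb{N}$, then $M$
    is immortal.
  \end{enumerate}
\end{proposition}

\begin{proof}
  A \emph{stack} is a sequence $d_0d_1\dots$ of digits in
  $\{0,\dots,13\}$. Its value is $\sum_j 2d_j28^{-j-1}\in[0,1]$. On
  values, pushing the digit $d$ is the map $c\mapsto(c+2d)/28$, and
  popping $d$ is the inverse map $c\mapsto 28c-2d$. As $I$ has length
  less than $2$, for $c\in I$ there is at most one digit $d$ with
  $28c-2d\in I$. We define a stack $\dec(c)$ as $d$ followed by
  $\dec(28c-2d)$ if this digit exists, and as $000\dots$ otherwise.
  Thus $\dec$ recovers a stack from its value, and it turns any push or
  pop between two points of $I$ into the same, legal, operation on
  stacks.

  Code the tape symbols and states of $M$ by binary blocks of one
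  common length. We store a configuration on three stacks, holding the
  tape to the left of the head, the rest of the tape, and the state.
  There are twelve \emph{commands} that push or pop $0$ or $1$ on one
  of these stacks, and we name them by the digits $1,\dots,12$. Write
  $\#$ for the digit $13$. For each transition of $M$ and each possible
  symbol to the left of the head, there is a word of commands that pops
  the corresponding block from each stack and then pushes the blocks
  that complete the step. Let $e_1,\dots,e_m$ be these words and let
  $N$ be the length of the \emph{table} $\#e_1\#\cdots\#e_m\#$.

  The coordinates $c_1,c_2,c_3$ hold the three stacks, $c_4$ holds what
  remains of the table, and $c_5$ holds a mode $0$, $\frac12$ or $1$.
  The map \emph{load} sets $c_4$ to the value of the table followed by
  zeros, and sends $(c_5,c_6,c_7)$ to $(0,4(1-c_5),0)$. Every other map
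  pops a digit from $c_4$, sets $c_6$ to $0$, adds $1/N$ to $c_7$, and
  passes from a mode $\mu$ to a mode $\mu'$ by
  $c_5\mapsto\mu'+4(c_5-\mu)$. These maps are:
  \begin{itemize}
  \item \emph{skip}: pop a given nonzero digit, with $\mu=\mu'=0$;
  \item \emph{begin}: pop $\#$, with $\mu=0$ and $\mu'=\frac12$;
  \item \emph{execute}: pop a given command and apply it to
    $(c_1,c_2,c_3)$, with $\mu=\mu'=\frac12$;
  \item \emph{end}: pop $\#$, with $\mu=\frac12$ and $\mu'=1$.
  \end{itemize}
  Only the execute maps change $c_1,c_2,c_3$. There are $28$ maps in
  all, and we index them by the $32$ letters with repetitions.

  A step of $M$ is simulated inside $[0,1]^7$ by loading, skipping to
  the appropriate word and executing it. This proves (1). Now consider
  an infinite orbit in $I^7$. Since $c_7$ stays bounded, it loads
  infinitely often. After the first load, $c_4$ and $c_5$ have their
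  intended values. From then on, popping a wrong digit from $c_4$ or
  using a map in the wrong mode would lead out of $I^7$, as would
  loading in a mode other than $1$. So between two loads exactly one of
  the words $e_i$ is executed. Applying $\dec$, we obtain three stacks
  on which an infinite sequence of these words can be executed legally.
  Cut the stacks into blocks, and replace the blocks that are never
  popped by arbitrary valid codes. This gives a configuration from
  which $M$ does not halt.
\end{proof}

\section{A maximum principle for compact opens}\label{sec:max}

In this section $U=D(\theta_1,\dots,\theta_n)$ is an integral compact
open of an affine scheme. We put $A=\Ofun(U)$ and assume that $n\geq2$
and that the $\theta_i$ are nonzero in $A$. Inside the function field
of $U$ we have $A=\bigcap_iA[1/\theta_i]$.

\begin{definition}
  Let $K$ be the set of maps $v:A\to[0,\infty]$ with $v(0)=\infty$,
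  $v(1)=0$, $v(cd)=v(c)+v(d)$ and $v(c+d)\geq\min(v(c),v(d))$, that are
  normalized by $\min_iv(\theta_i)=1$. We set
  \begin{align*}
    W_i=\{v\in K\mid v(\theta_i)=1\},\quad
    \Omega_i=\{v\in K\mid v(\theta_i)\leq2\},\quad
    \partial\Omega_i=\{v\in K\mid v(\theta_i)=2\}.
  \end{align*}
\end{definition}

The $W_i$ cover $K$. Each $v\in K$ induces a valuation on the fraction
field of $A/v^{-1}(\infty)$, and we evaluate fractions in this field
whenever their denominators have finite value. In particular, for
$\varphi\in A[1/\theta_i]$ the function $v\mapsto v(\varphi)$ is
defined and bounded below on $\Omega_i$.

Suppose that $w$ is a valuation of the function field, of any rank,
which is non-negative on $A$ and has $\gamma=\min_iw(\theta_i)>0$. Then
\begin{align}\label{eq:real}
  v(c)=\sup\{\,m/m'\mid m\geq0,\ m'\geq1,\ m'w(c)\geq m\gamma\,\}
\end{align}
defines an element of $K$, and $v(c)>v(d)$ implies $w(c)>w(d)$.

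\begin{lemma}\label{lem:nonempty}
  If $U$ is not affine, then $K$ is not empty.
\end{lemma}

\begin{proof}
  The $\theta_i$ lie in a prime ideal $\mathfrak p$ of $A$. Apply
  \eqref{eq:real} to a valuation ring dominating $A_{\mathfrak p}$.
\end{proof}

The next lemma is the analogue of Rossi's principle \cite{Rossi}. As in
complex analysis, it is proved by solving a Cousin problem.

\begin{lemma}\label{lem:rossi}
  Let $\varphi\in A[1/\theta_i]$. If $v(\varphi)>0$ for all
  $v\in\partial\Omega_i$, then $v(\varphi)\geq0$ for all $v\in\Omega_i$.
\end{lemma}

\begin{proof}
  Put $\sigma_i=\theta_i$ and $\sigma_j=\theta_j^2$ for $j\neq i$, so
  that $v(\sigma_i)\leq v(\sigma_j)$ on $\Omega_i$. For a subring
  $A'\subseteq A$ containing $\theta_1,\dots,\theta_n$ and for
  $j\neq i$, let
  \begin{align*}
    C_j(A')=A'[\sigma_1/\sigma_i,\dots,\sigma_n/\sigma_i,\sigma_i/\sigma_j].
  \end{align*}
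  We claim that $\varphi$ is integral over $C_j(A)$. Let $w$ be a
  valuation of the function field that is non-negative on this ring.
  If $w(\theta_i)=0$, then $w(\varphi)\geq0$. Otherwise
  $w(\sigma_i)=w(\sigma_j)=\min_lw(\sigma_l)>0$, so \eqref{eq:real}
  gives a $v$ with $v(\theta_j)=1$ and $v(\theta_i)=2$. Hence
  $v(\varphi)>0$ and $w(\varphi)>0$. The claim follows from the
  valuative criterion for integrality.

  Choose a finitely generated $A'$ such that
  $\varphi\in A'[1/\theta_i]$ and $\varphi$ is integral over every
  $C_j(A')$. The powers of $\varphi$ then span a finite
  $C_j(A')$-module, so there is an $e$ with
  $\sigma_i^e\varphi^N\in C_j(A')$ for all $N\geq0$ and $j\neq i$.

  Let $X$ be the blow-up of $\Spec(A')$ in
  $\langle\sigma_1,\dots,\sigma_n\rangle$, with its affine charts
  $X_l=\Spec A'[\sigma_1/\sigma_l,\dots,\sigma_n/\sigma_l]$. We have
  $X_i\cap X_j=\Spec C_j(A')$, and $\Ofun_X(m)$ is the ideal sheaf
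  generated by $\sigma_l^m$ on $X_l$. By Serre vanishing
  \cite[Thm.\ III.5.2]{Hartshorne} we can fix $m\geq0$ with
  $H^1(X,\Ofun_X(m))=0$. Given $N$, consider the rational function
  $\sigma_i^{m+e}\varphi^N$ on $X_i$ and $0$ on the other charts. The
  differences on overlaps form a \v{C}ech cocycle of $\Ofun_X(m)$. So
  there are sections $s_l$ of $\Ofun_X(m)$ over $X_l$ with
  \begin{align*}
    \sigma_i^{m+e}\varphi^N-s_i=-s_j\quad\text{for all }j\neq i.
  \end{align*}
  This common value lies in every $A[1/\theta_l]$ and hence in $A$.
  For $v\in\Omega_i$ we also have $v(s_i)\geq0$, and therefore
  $(m+e)v(\theta_i)+Nv(\varphi)\geq0$. As $m$ and $e$ do not depend on
  $N$, we get $v(\varphi)\geq0$.
\end{proof}

\begin{definition}
  An element $e\in A[1/\theta_i]$ is \emph{invertible on} $\Omega_i$ if
  there is an $e'\in A[1/\theta_i]$ with $v(ee')=0$ for all
  $v\in\Omega_i$. A function $\Omega_i\to[-\infty,\infty)$ is
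  \emph{admissible} if it is a maximum of finitely many functions
  \begin{align}\label{eq:basic}
    v\mapsto -v(c)+r_1v(e_1)+\dots+r_mv(e_m)
  \end{align}
  with $c\in A[1/\theta_i]$, real $r_k$, and $e_k$ invertible on $\Omega_i$.
\end{definition}

If $e$ is invertible on $\Omega_i$, then $v(e)$ is bounded there.
Admissible functions are thus bounded above. They are closed under sums
and finite maxima.

\begin{proposition}\label{prop:max}
  Let $G$ be admissible on $\Omega_i$ and $\mu\in\R$. If $G\leq\mu$ on
  $\partial\Omega_i$, then $G\leq\mu/2$ on $W_i$.
\end{proposition}

\begin{proof}
  We may assume that $G$ has the form \eqref{eq:basic}. Then so does
  $G'=G-\frac\mu2v(\theta_i)$, and $G'\leq0$ on $\partial\Omega_i$. Let
  $\eta>0$. Subtracting $2\eta v(\theta_i)$ and approximating the
  coefficients, we find a $G''$ of the form \eqref{eq:basic} with
  rational $r_k$ and $G'-5\eta\leq G''\leq G'-\eta$. A positive
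  multiple of $G''$ equals $-v(\varphi)$ for some
  $\varphi\in A[1/\theta_i]$, so $G''\leq0$ on $\Omega_i$ by
  Lemma~\ref{lem:rossi}. As $\eta$ was arbitrary, $G'\leq0$ on $\Omega_i$.
\end{proof}

\section{The scheme of a Turing machine}\label{sec:scheme}

Fix a Turing machine $M$ and the maps $F_\ell$ of
Proposition~\ref{prop:maps}. Let $\hat F_\ell$ be the $8\times8$
matrix, with rows and columns indexed by $0,\dots,7$, such that
$\hat F_\ell(1,c)=(1,F_\ell(c))$. Choose an integer $a\geq100$ that is
a common denominator of all entries of these matrices and bounds their
absolute values. We put
\begin{align*}
  \Lambda=a^2,\qquad E=a^4,\qquad \varepsilon=\frac1{100a},
\end{align*}
and let $\rho$ be the positive root of $\rho^2+a\rho=1$. Note that
$\rho^{-1}=a+\rho$ lies between $a$ and $a+1$.

\subsection{A system of recurrences}

We use the $47$ variables
\begin{align*}
  x,\ y,\ y',\ y'',\qquad
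  p_j,\ \bar p_j,\ q_j,\ \bar q_j\quad(1\leq j\leq7),\qquad
  u_l,\ b_l,\ w_l\quad(1\leq l\leq5)
\end{align*}
and one further variable $z^*$ for each variable $z$ in this list. We
also write $p_0=y$ and $q_0=y'$. The variables $x$ and $y$ will provide
two scales, one growing like $\Lambda^t$ and one decaying like
$\rho^t$. The $p_j$ and $q_j$ will carry a point of an orbit in their
exponents, the $b_l$ the current letter, and the $u_l$ all future
letters.

The \emph{local relations} involve three more symbols $\tau^-,\tau,\tau^+$:
\begin{align}
  &\tau=xy,\qquad \tau^+=x^\Lambda y',\qquad
    (\tau^-)^\Lambda=x\,(y^ay')^\Lambda \tag{L1}\label{L1}\\
  &y=(y')^ay'',\qquad p_j\bar p_j=y,\qquad q_j\bar q_j=y' \tag{L2}\label{L2}\\
  &b_l^2=b_l,\qquad u_l=b_l+yw_l \tag{L3}\label{L3}\\
  &z^*=z^{200a} \tag{L4}\label{L4}
\end{align}
The \emph{transition relations} involve a second copy $z^+$ of each
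variable, standing for its value at the next time:
\begin{align}
  &x^+=x^\Lambda,\qquad y^+=y',\qquad (y')^+=y'' \tag{T1}\label{T1}\\
  &y\,u_l^+=u_l^2-u_l \tag{T2}\label{T2}
\end{align}
In addition, for each letter $\ell$ and $1\leq j\leq7$ we take the two
equations
\begin{align}
  (p_j^+)^a=\prod_{m=0}^7q_m^{\,a(\hat F_\ell)_{jm}},\qquad
  (q_j^+)^a=\prod_{m=0}^7\big(p_mq_m^{-a}\big)^{a(\hat F_\ell)_{jm}}
  \tag{T3}\label{T3}
\end{align}
move all negative powers to the other side, and multiply both sides by
\begin{align*}
  \chi_\ell(b)=\prod_{\ell_l=1}b_l\prod_{\ell_l=0}(1-b_l).
\end{align*}
The results are the remaining transition relations. We identify each
relation with the difference of its two sides. This gives $75$ local
and $456$ transition relations, all of them polynomials with integer
coefficients and of degree at most $E$.

\subsection{From recurrences to schemes}

Let $P$ be the polynomial ring over $\Z$ in indeterminates $\theta_i$
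and $Z_{z,i}$, where $i\in\Z/12$ and $z$ runs through the $94$
variables. We write
\begin{align*}
  z(i)=\frac{Z_{z,i}}{\theta_i},\qquad
  f=\sum_{i\text{ even}}\theta_i,\qquad g=\sum_{i\text{ odd}}\theta_i,
\end{align*}
and $\mathbf z(i)$ for the tuple of all $z(i)$. To a relation $R$ and
$i\in\Z/12$ we associate the element
\begin{align*}
  R_i=\begin{cases}
    \theta_i^E\,R\big(\theta_{i-1},\theta_i,\theta_{i+1},\mathbf z(i)\big)
      &\text{if $R$ is local,}\\
    (\theta_i\theta_{i+1})^E\,R\big(\mathbf z(i),\mathbf z(i+1)\big)
      &\text{if $R$ is a transition relation}
  \end{cases}
\end{align*}
of $P$. Following Hochster \cite{Hochster}, to \emph{force} a condition
$h\in\langle h_1,\dots,h_m\rangle$ means to adjoin new indeterminates
$T_1,\dots,T_m$ subject to $h=h_1T_1+\dots+h_mT_m$.

\begin{definition}
  The ring $B$ is obtained from $P$ by forcing the conditions
  \begin{align}
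    R_i&\in\langle\,\theta_k^{8E}\mid k\in\Z/12\,\rangle
      &&\text{for all relations $R$ and all $i$,}\label{F1}\\
    \theta_i\theta_j&\in\langle\,\theta_k^4\mid k\in\Z/12\,\rangle
      &&\text{for all $\{i,j\}$ with $j\notin\{i-1,i,i+1\}$,}\label{F2}\\
    \theta_i^2&\in\langle f,g\rangle
      &&\text{for all $i$.}\label{F3}
  \end{align}
  The \emph{scheme of} $M$ is the compact open
  $U=D(f,g)\subseteq\Spec(B)$.
\end{definition}

\begin{lemma}\label{lem:geometry}
  We have $U=D(\theta_1,\dots,\theta_{12})$. Moreover, $U$ is a
  Zariski locally trivial bundle of affine spaces over
  $(\Aff^2\setminus\{0\})\times\Aff^{1138}$. In particular it is
  integral, and smooth over $\Z$ of relative dimension $71838$.
\end{lemma}

\begin{proof}
  The first claim follows from \eqref{F3}. The ring $P$ has
  $12\cdot95=1140$ indeterminates, and $f,g$ are part of a linear
  system of coordinates. Each forcing equation is linear in its own set
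  of new indeterminates, with coefficients that have no common zero on
  $D(f,g)\subseteq\Spec(P)$. Locally it can thus be solved for one of
  them. The relative dimension is $1140+11\cdot(12\cdot531+54)+12$.
\end{proof}

\section{From infinite computations to non-affine schemes}\label{sec:immortal}

In this section we assume that $M$ is immortal and fix a field $k$. We
construct a point of $\Spec(B)$ with values in a ring of series over
$k$, and use it to show that $U_k$ is not affine.

\subsection{A ring of series}

Let $V$ be the valuation ring of the field of Hahn series $k((Y^\R))$,
with valuation $\ord$. This field is spherically complete, meaning that
every nested sequence of balls has a common point
\cite{Kaplansky,PoonenHahn}. In particular it is complete. Let $\Ser$
be the ring of formal sums $h=\sum_{\lambda\geq0}c_\lambda X^\lambda$,
with real exponents and $c_\lambda\in V$, such that for each $N$ only
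finitely many $\lambda$ satisfy $\lambda+\ord(c_\lambda)\leq N$. For
$0<s<1$ we have the Gauss valuation
\begin{align*}
  \nu_s(h)=\min_\lambda\big(s\lambda+(1-s)\ord(c_\lambda)\big).
\end{align*}
It is multiplicative, as one sees by looking in each factor at the
least $\lambda$ attaining the minimum. So $\Ser$ is a domain. It is
complete for $\nu=2\nu_{1/2}$. For $t\in\Z$ put
\begin{align*}
  \tau_t=X^{\Lambda^t}Y^{\rho^t}.
\end{align*}
Then $\nu(\tau_t)\geq1$, and $\nu(\tau_t)\to\infty$ as $|t|\to\infty$.
For integers $N,m\geq1$ we can therefore define ideals
\begin{align*}
  I_N=\Big\{\sum_{t}\tau_t^Nc_t~\Big|~c_t\in\Ser\Big\},\qquad
  J_m=\Big\{\sum_{t'-t\geq2m}\tau_t\tau_{t'}c_{tt'}~\Big|~c_{tt'}\in\Ser\Big\}.
\end{align*}

\begin{lemma}\label{lem:division}
  Let $n\geq2m$ and $N+2\leq a^m$. For $i\in\Z/n$ put
  $\vartheta_i=\sum_{t\equiv i}\tau_t$. Then
  $J_m\subseteq I_{N+1}\subseteq\langle\,\vartheta_i^N\mid i\in\Z/n\,\rangle$.
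\end{lemma}

\begin{proof}
  If $t'-t\geq2m$, then $\Lambda^{t'}\geq a^m\Lambda^{t+m}$ and
  $\rho^t\geq a^m\rho^{t+m}$, so $\tau_{t+m}^{N+2}$ divides
  $\tau_t\tau_{t'}$. For fixed $t$ the quotients tend to $0$ as
  $t'\to\infty$. Summing over $t'$ first shows that
  $J_m\subseteq I_{N+2}\subseteq I_{N+1}$. More precisely, an element
  of $J_m$ with all $\nu(c_{tt'})\geq\kappa$ can be written as
  $\sum_t\tau_t^{N+1}c_t$ with all $\nu(c_t)\geq\kappa+1$.

  Now let $h=\sum_t\tau_t^{N+1}c_t$ with all $\nu(c_t)\geq\kappa$, and
  put $h_i=\sum_{t\equiv i}\tau_tc_t$. Expand
  $\sum_i\vartheta_i^Nh_i$. The terms in which all summation indices
  agree add up to $h$. Every other term involves two indices at
  distance at least $n$. By the first paragraph,
  $h-\sum_i\vartheta_i^Nh_i$ has the same form as $h$, with $\kappa+1$
  in place of $\kappa$. Since $\nu(h_i)\geq\kappa$, we can iterate and
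  pass to the limit.
\end{proof}

\subsection{Solving the equations}

\begin{lemma}\label{lem:solution}
  There are elements $z[t]\in\Ser$, for each variable $z$ and each
  $t\in\Z$, such that $(\tau_{t-1},\tau_t,\tau_{t+1},\mathbf z[t])$
  satisfies the local relations and $(\mathbf z[t],\mathbf z[t+1])$
  satisfies the transition relations.
\end{lemma}

\begin{proof}
  Take an orbit $(c[t])_{t\in\Z}$ in $[0,1]^7$ with letters $\ell[t]$,
  and set
  \begin{align*}
    x[t]&=X^{\Lambda^t}, & y[t]&=Y^{\rho^t}, &
    y'[t]&=Y^{\rho^{t+1}}, & y''[t]&=Y^{\rho^{t+2}},\\
    b[t]&=\ell[t], & p_j[t]&=Y^{\rho^tc_j[t]}, &
    q_j[t]&=Y^{\rho^{t+1}c_j[t]}.
  \end{align*}
  As $0\leq c_j[t]\leq1$, the relations \eqref{L2} determine elements
  $\bar p_j[t],\bar q_j[t]$ of $V$. The relations \eqref{L1},
  \eqref{L2}, \eqref{T1}, and \eqref{T3} for $\ell=\ell[t]$, follow by
  comparing exponents and using $\rho^t=a\rho^{t+1}+\rho^{t+2}$. For
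  the other letters $\chi_\ell(b[t])=0$.

  Fix $l$. By Hensel's lemma, $u\mapsto u^2-u$ maps the ball
  $b_l[t]+y[t]V$ isometrically onto $y[t]V$. Hence
  $u\mapsto(u^2-u)/y[t]$ is a bijection from this ball to $V$, and its
  inverse $\psi_t:V\to V$ maps balls onto balls. By spherical
  completeness we can choose $u_l[0]$ in the intersection of the nested
  balls $\psi_0\psi_1\cdots\psi_r(V)$. We define $u_l[t]$ for $t>0$ by
  \eqref{T2}, and for $t<0$ by $u_l[t]=\psi_t(u_l[t+1])$. Then
  $u_l[t]\in b_l[t]+y[t]V$ for all $t$, which gives $w_l[t]$. The
  remaining variables are defined by \eqref{L4}.
\end{proof}

\begin{lemma}\label{lem:point}
  The homomorphism $P\to\Ser$ given by
  \begin{align*}
    \theta_i\mapsto\sum_{t\equiv i\ (12)}\tau_t,\qquad
    Z_{z,i}\mapsto\sum_{t\equiv i\ (12)}\tau_t\,z[t]
  \end{align*}
  extends to $B$.
\end{lemma}

\begin{proof}
  We have to check the forced conditions in $\Ser$. Each monomial of
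  $R_i$ is a product of indeterminates with index $i-1$, $i$ or $i+1$,
  at least one of which has index $i$. Substitute the sums and expand.
  For $t\equiv i$, the terms whose summation indices all lie in
  $\{t-1,t,t+1\}$ add up to a multiple of the relation $R$ at time $t$,
  which vanishes by Lemma~\ref{lem:solution}. Every other term involves
  two indices at distance at least $11$. So $R_i$ maps into $J_5$, and
  \eqref{F1} follows from Lemma~\ref{lem:division} with
  $(n,m,N)=(12,5,8E)$.

  The products in \eqref{F2} map into $J_1$, and we apply the lemma
  with $(n,m,N)=(12,1,4)$. Finally, $\theta_i^2$ maps into $I_2+J_1$,
  and \eqref{F3} follows from the case $(n,m,N)=(2,1,1)$.
\end{proof}

\begin{proposition}\label{prop:immortal}
  If $M$ is immortal, then $U_k$ is not affine.
\end{proposition}

\begin{proof}
  Suppose that $U_k$ is affine. Then the $\theta_i$ generate the unit
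  ideal of $\Ofun(U_k)$. Pulling back along the homomorphism of
  Lemma~\ref{lem:point}, we get an equation $1=\sum_i\theta_ih_i$ with
  $h_i\in\bigcap_j\Ser[1/\theta_j]$. As $\nu_{1/2}(\theta_i)>0$, we
  reach a contradiction if we show that $\nu_s(h)\geq0$ for every $s$
  and every nonzero $h$ in this intersection.

  Choose $N$ with $\theta_j^Nh\in\Ser$ for all $j$, and put
  \begin{align*}
    \omega(s)=\min_j\nu_s(\theta_j)=\min_{t\in\Z}\big(s\Lambda^t+(1-s)\rho^t\big).
  \end{align*}
  Then $\nu_s(h)\geq-N\omega(s)$, and $\omega(s)$ tends to $0$ at both
  ends of $(0,1)$. It thus suffices to show that $s\mapsto\nu_s(h)$ is
  concave, and this can be checked near each $s_0$.

  The expression $s_0\Lambda^t+(1-s_0)\rho^t$ is strictly convex in
  $t$. An integer $t$ minimizing it is therefore the only minimizer in
  its residue class $j$ modulo $12$. Hence
  $\nu_s(\theta_j)=\nu_s(\tau_t)$ for $s$ near $s_0$, which is an
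  affine function of $s$. On the other hand, $\nu_s(\theta_j^Nh)$ is a
  minimum of affine functions of $s$. So
  $\nu_s(h)=\nu_s(\theta_j^Nh)-N\nu_s(\theta_j)$ is concave near $s_0$.
\end{proof}

\section{From non-affine schemes to infinite computations}\label{sec:mortal}

We now drop the assumption on $M$ and apply Section~\ref{sec:max} to
the scheme $U=D(\theta_1,\dots,\theta_{12})$ over $\Z$. For $t\in\Z$,
the symbols $\theta_t$, $z(t)$, $W_t$ and $\Omega_t$ refer to the
residue class of $t$.

\subsection{The relations at a valuation}

Let $v\in K$. By \eqref{F1} we have $v(R_t)\geq8E$ for every relation
$R$. Dividing by the powers of $\theta_t$ and $\theta_{t+1}$, we see
that \emph{the local relations hold for $\mathbf z(t)$ on $\Omega_t$,
and the transition relations hold for $\mathbf z(t),\mathbf z(t+1)$ on
$\Omega_t\cap\Omega_{t+1}$, up to errors of value at least $4E$.} In
particular, if one side of a relation has value less than $4E$, then
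both sides have the same value. We omit the argument $t$ from the
variables when it is clear from the context.

\begin{lemma}\label{lem:local}
  For every $t\in\Z$ the following hold.
  \begin{enumerate}
  \item $\Omega_t\subseteq W_{t-1}\cup W_t\cup W_{t+1}$ and
    $\Omega_t\cap\Omega_{t+1}\subseteq W_t\cup W_{t+1}$.
  \item On $\Omega_t$, each of the $47$ unstarred variables has value at
    least $-\varepsilon$.
  \item The elements $x,y,y',y'',p_j,\bar p_j,q_j,\bar q_j$ are
    invertible on $\Omega_t$ and have value at most $3$ there.
  \item On $W_t$ we have $v(x)\geq1/(2\Lambda)$ and $v(y)\geq50\varepsilon$.
  \item If $v\in\Omega_t$ and $v(y)>\varepsilon$, then $u_l$ and $b_l$
    have non-negative value and the same residue, which is $0$ or $1$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1) If $v\in\Omega_t\cap W_j$, then $v(\theta_t\theta_j)\leq3$, so
  $j\in\{t-1,t,t+1\}$ modulo $12$ by \eqref{F2}. Both inclusions follow.

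  (2) We have $v(z^*)\geq-v(\theta_t)\geq-2$, so $200a\,v(z)\geq-2$ by
  \eqref{L4}.

  (3) By \eqref{L1}, $v(x)+v(y)=v(\theta_t)\leq2$. Then \eqref{L2} gives
  \begin{align}\label{eq:sums}
    av(y')+v(y'')=v(y),\quad v(p_j)+v(\bar p_j)=v(y),\quad
    v(q_j)+v(\bar q_j)=v(y').
  \end{align}
  The upper bounds follow from (2). These equations also show that each
  of the listed elements is a factor of a product with the same value
  as $\theta_t$, and is thus invertible on $\Omega_t$.

  (4) On $W_t$ we have $v(x),v(y)\leq1+\varepsilon$, and hence
  $v(y')\leq2/a$. As $v(\theta_{t\pm1})\geq1$, the last two relations
  of \eqref{L1} give
  \begin{align*}
    \Lambda v(x)\geq1-v(y')\geq\tfrac12,\qquad
    av(y)\geq1-v(x)/\Lambda-v(y')\geq\tfrac12.
  \end{align*}

  (5) This follows from \eqref{L3}, since $v(yw_l)>0$.
\end{proof}

\begin{definition}
  A \emph{compatible family ending at} $T\in\Z$ consists of admissible
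  functions $G_t$ on $\Omega_t$ for all $t\leq T$, such that
  $G_t=G_{t+1}$ on $\Omega_t\cap\Omega_{t+1}$ for $t<T$.
\end{definition}

Note that we do not require any relation between $G_t$ and $G_{t+12}$,
although they have the same domain. The following lemma is the only way
in which we use the maximum principle.

\begin{lemma}\label{lem:propagation}
  Let $(G_t)$ be a compatible family ending at $T$. Assume that
  $G_T\leq0$ on $W_T$, and that there is a constant $C$ with
  $G_t\leq C(a+1)^{-t}$ on $W_t$ for all $t\leq T$. Then $G_t\leq0$ on
  $\Omega_t$ for all $t<T$.
\end{lemma}

\begin{proof}
  By \eqref{T1}, the functions $\Lambda^{-t}v(x(t))$ agree on overlaps.
  So for $\eta>0$ the functions $G_t'=G_t-\eta\Lambda^{-t}v(x(t))$ form
  a compatible family. Let $\mu_t$ be the least non-negative upper
  bound of $G'_t$ on $W_t$. Then $\mu_T=0$. Since $\Lambda>a+1$,
  Lemma~\ref{lem:local}(4) shows that $\mu_t=0$ for all sufficiently
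  negative $t$, so $\mu=\max_t\mu_t$ exists. For $t<T$ we have
  $G'_t\leq\mu$ on all of $\Omega_t$, by compatibility and
  Lemma~\ref{lem:local}(1). Proposition~\ref{prop:max} now gives
  $\mu_t\leq\mu/2$. Hence $\mu=0$, and we let $\eta$ tend to $0$.
\end{proof}

Our first application shows that the value of $y$ decays at exactly the
rate $\rho$. On $\Omega_t$ put
\begin{align*}
  \beta_t=v(y)+\rho\,v(y'),\qquad \delta_t=v(y')-\rho\,v(y).
\end{align*}
By \eqref{T1} and \eqref{eq:sums}, passing from $t$ to $t+1$ replaces
$(v(y),v(y'))$ by $(v(y'),v(y)-av(y'))$. So on
$\Omega_t\cap\Omega_{t+1}$ we have
\begin{align}\label{eq:eigen}
  \beta_{t+1}=\rho\,\beta_t,\qquad\delta_{t+1}=-\rho^{-1}\delta_t.
\end{align}

\begin{lemma}\label{lem:rate}
  On $\Omega_t$ we have $v(y')=\rho\,v(y)$ and
  $v(y)\geq50\rho\varepsilon$. On $\Omega_t\cap\Omega_{t+1}$ we have
  $v(y(t))\geq50\varepsilon$.
\end{lemma}

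\begin{proof}
  On $W_t$ we have $|\delta_t|\leq4$ and $\beta_t\geq49\varepsilon$.
  For $\eta>0$ and either choice of sign, the functions
  \begin{align*}
    G_t=\pm(-\rho)^t\delta_t-\eta\rho^{-t}\beta_t
  \end{align*}
  are compatible by \eqref{eq:eigen}. They are at most $4\rho^t$ on
  $W_t$, and $G_T\leq0$ on $W_T$ for all large $T$. By
  Lemma~\ref{lem:propagation} every $G_t$ is non-positive. Letting
  $\eta$ tend to $0$ gives $\delta_t=0$. Thus
  $v(y(t+1))=\rho\,v(y(t))$ on overlaps, and the lower bounds follow
  from parts (1) and (4) of Lemma~\ref{lem:local}.
\end{proof}

\subsection{Reading off the future letters}

The maximum principle controls convex conditions only. To follow a
single orbit, rather than an average of orbits, we need each valuation
to determine all of its future letters. This is the purpose of the
variables $u_l$. Consider the rational map
\begin{align*}
  \Phi(u,y,y')=\Big(\frac{u^2-u}{y},\ y',\ \frac{y}{(y')^a}\Big)
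\end{align*}
and write $u^{(r)}$ and $y^{(r)}$ for the first two coordinates of its
$r$-th iterate. Each step loses some precision in $u$, but the total
loss is finite because $\sum_r\rho^r$ converges.\footnote{Discs of
positive radius whose points share an infinite itinerary are familiar
from the wandering domains of non-archimedean dynamics \cite{Benedetto}.}

\begin{lemma}\label{lem:stable}
  Let $(u,y,y')$ and $(\tilde u,\tilde y,\tilde y')$ be triples in a
  field with a real valuation $v$. Assume that $0<v(y)\leq3$, that
  $v(y')=\rho\,v(y)$, and that $u-\tilde u$, $\tilde y/y-1$ and
  $\tilde y'/y'-1$ have value at least $5$. Then for all $r\geq0$
  \begin{align*}
    v\big(u^{(r)}-\tilde u^{(r)}\big)>\min\big(0,v(u^{(r)})\big).
  \end{align*}
\end{lemma}

\begin{proof}
  The $y^{(r)}$ are Laurent monomials in $y,y'$. They satisfy
  $v(y^{(r)})=\rho^rv(y)$ and $v(\tilde y^{(r)}/y^{(r)}-1)\geq5$. Put
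  \begin{align*}
    m_r=\min\big(0,v(u^{(r)})\big),\qquad h_r=5-\sum_{j<r}v(y^{(j)})>1.
  \end{align*}
  We show by induction that $v(u^{(r)}-\tilde u^{(r)})\geq h_r+m_r$.
  This holds for $r=0$. If it holds for $r$, then
  $v(\tilde u^{(r)})\geq m_r$. Dropping the superscripts $(r)$ on the
  right, we have
  \begin{align*}
    u^{(r+1)}-\tilde u^{(r+1)}
    =\frac{(u-\tilde u)(u+\tilde u-1)}{y}
     +\frac{\tilde u^2-\tilde u}{\tilde y}\Big(\frac{\tilde y}{y}-1\Big),
  \end{align*}
  which has value at least $h_r+2m_r-v(y^{(r)})$. If $m_r=0$, this
  bound is $h_{r+1}$. If $m_r<0$, then $m_{r+1}=2m_r-v(y^{(r)})$ and
  the bound is $h_r+m_{r+1}$. In both cases it is at least
  $h_{r+1}+m_{r+1}$.
\end{proof}

On $\Omega_t$, let $u_l^{(r)}(t)$ be obtained by iterating $\Phi$ on
$(u_l(t),y(t),y'(t))$. It is an element of $A[1/\theta_t]$ divided by a
monomial in $y(t)$ and $y'(t)$. Hence $-v(h)$ is admissible for every
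integer polynomial $h$ in the $u_l^{(r)}(t)$.

\begin{proposition}\label{prop:letters}
  Let $v\in\Omega_t$ and $r\geq0$. Each $u_l^{(r)}(t)$ differs from $0$
  or from $1$ by an element of value at least $50\rho^{r+1}\varepsilon$.
  The five residues thus form a letter $\ell_r(t)$, depending on $v$.
  On $\Omega_t\cap\Omega_{t+1}$ we have $\ell_{r+1}(t)=\ell_r(t+1)$,
  and $\ell_0(t)$ is the residue of $b(t)$.
\end{proposition}

\begin{proof}
  On $\Omega_t\cap\Omega_{t+1}$, compare the triple
  $(u_l,y,y')(t+1)$ with the image of $(u_l,y,y')(t)$ under $\Phi$. By
  \eqref{T1}, \eqref{T2} and \eqref{L2}, the three errors in
  Lemma~\ref{lem:stable} have value at least $4E-3$. The other
  hypotheses hold by Lemmas~\ref{lem:local} and~\ref{lem:rate}. So
  \begin{align}\label{eq:close}
    v\big(u_l^{(r)}(t+1)-u_l^{(r+1)}(t)\big)>\min\big(0,v(u_l^{(r)}(t+1))\big).
  \end{align}
  It follows that for every $T$ the functions
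  \begin{align*}
    G_t=\max\big(0,-v(u_l^{(T-t)}(t))\big)
  \end{align*}
  form a compatible family ending at $T$. We have $G_T=0$ on $W_T$ by
  parts (4) and (5) of Lemma~\ref{lem:local}. One application of $\Phi$
  takes $\max(0,-v(u))$ to at most twice that number plus $3$, so
  $G_t\leq4\cdot2^{T-t}$. By Lemma~\ref{lem:propagation} we conclude
  that $v(u_l^{(r+1)}(t))\geq0$ on $\Omega_t$ for all $t$ and $r\geq0$.
  Therefore
  \begin{align*}
    v\big(u_l^{(r)}(u_l^{(r)}-1)\big)\geq v(y^{(r)})=\rho^rv(y)
    \geq50\rho^{r+1}\varepsilon.
  \end{align*}
  As the two factors differ by $1$, one of them has value $0$. This
  proves the first claim. The claims about overlaps follow from
  \eqref{eq:close}, and from Lemmas~\ref{lem:rate}
  and~\ref{lem:local}(5).
\end{proof}

\begin{corollary}\label{cor:piecewise}
  For each word $\pi$ of $r$ letters, let $G_\pi$ be a bounded
  admissible function on $\Omega_t$. Then the function that equals
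  $G_\pi$ wherever $(\ell_0(t),\dots,\ell_{r-1}(t))=\pi$ is admissible.
\end{corollary}

\begin{proof}
  Put $h_\pi=\prod_{j<r}\chi_{\pi_j}(u^{(j)}(t))$. By
  Proposition~\ref{prop:letters}, $v(h_\pi)=0$ where the letters spell
  $\pi$, and $v(h_\pi)\geq50\rho^r\varepsilon$ elsewhere. So the
  function in question is $\max_\pi\big(G_\pi-v(h_\pi^N)\big)$ for
  large $N$.
\end{proof}

\subsection{Recovering an orbit}

\begin{proposition}\label{prop:mortal}
  If $U$ is not affine, then $M$ is immortal.
\end{proposition}

\begin{proof}
  On $\Omega_t$, write $v(p),v(q)\in\R^8$ for the vectors with entries
  $v(p_j)$ and $v(q_j)$, where $0\leq j\leq7$, and put
  \begin{align*}
    \zeta_t=v(p)+\rho\,v(q).
  \end{align*}
  The entry of $\zeta_t$ with index $0$ is $\beta_t$.

  Let $v\in\Omega_t\cap\Omega_{t+1}$ and $\ell=\ell_0(t)$. Then
  $v(\chi_\ell(b(t)))=0$ by Proposition~\ref{prop:letters}. The
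  monomials obtained from \eqref{T3} have value at most $3E$, so the
  equations \eqref{T3} for this $\ell$ become exact equalities of
  values. Together with \eqref{T1} and \eqref{eq:sums} they read
  \begin{align*}
    v(p(t+1))=\hat F_\ell\,v(q(t)),\qquad
    v(q(t+1))=\hat F_\ell\big(v(p(t))-a\,v(q(t))\big).
  \end{align*}
  Since $1-a\rho=\rho^2$, we obtain
  \begin{align}\label{eq:zeta}
    \zeta_{t+1}=\rho\,\hat F_{\ell_0(t)}\,\zeta_t
    \quad\text{on }\Omega_t\cap\Omega_{t+1}.
  \end{align}

  Fix $T$. For $t\leq T$ define $\xi_t:\Omega_t\to\R^8$ by
  \begin{align*}
    \xi_t=\rho^{-t}\,\hat F_{\ell_{T-t-1}(t)}\cdots\hat F_{\ell_0(t)}\,\zeta_t.
  \end{align*}
  These functions agree on overlaps by \eqref{eq:zeta} and
  Proposition~\ref{prop:letters}. By Corollary~\ref{cor:piecewise},
  every linear combination of the entries $\xi_{t,j}$ is admissible.
  For $1\leq j\leq7$ we thus get two compatible families
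  \begin{align}\label{eq:families}
    -\xi_{t,j}-\tfrac14\xi_{t,0}\qquad\text{and}\qquad
    \xi_{t,j}-\tfrac54\xi_{t,0}.
  \end{align}
  On $W_T$ we have $\beta_T\geq50\varepsilon$, and each entry of
  $\zeta_T$ lies in $[-2\varepsilon,\beta_T+2\varepsilon]$ by
  Lemma~\ref{lem:local}(2) and \eqref{eq:sums}. So for $t=T$ both
  functions are non-positive on $W_T$. Moreover, each $\hat F_\ell$ has
  operator norm at most $8a$ for the maximum norm, and $a\rho<1$. Hence
  $\xi_t$ is bounded by a constant multiple of $8^{-t}$. By
  Lemma~\ref{lem:propagation}, the functions \eqref{eq:families} are
  non-positive on $W_t$ for all $t\leq T$.

  Now suppose that $U$ is not affine. By Lemma~\ref{lem:nonempty} there
  are $t$ and $v\in W_t$. For this $v$, define an orbit by
  \begin{align*}
    (1,c[0])=\zeta_t/\beta_t,\qquad c[r+1]=F_{\ell_r(t)}(c[r]).
  \end{align*}
  Taking $T=t+r$ above, $\xi_t$ is a positive multiple of $(1,c[r])$,
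  and so $c[r]\in I^7$. This holds for all $r\geq0$, and $M$ is
  immortal by Proposition~\ref{prop:maps}.
\end{proof}

\section{Undecidability of affineness}\label{sec:main}

\begin{theorem}\label{thm:main}
  From a Turing machine $M$ one can compute a finitely presented ring
  $B$ and $f,g\in B$, such that $U=D(f,g)\subseteq\Spec(B)$ has the
  following properties:
  \begin{enumerate}
  \item $U$ is a bundle of affine spaces over
    $(\Aff^2\setminus\{0\})\times\Aff^{1138}$, smooth of relative
    dimension $71838$ over $\Z$.
  \item For every nonzero ring $R$, the base change $U_R$ is affine if
    and only if $M$ is mortal.
  \end{enumerate}
  Consequently, no algorithm decides whether a scheme of finite
  presentation over $\Z$ is affine. Over every field, no algorithm
  decides whether a smooth rational quasi-affine variety of dimension
  $71838$, given with integer coefficients, is affine.
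\end{theorem}

\begin{proof}
  The construction in Section~\ref{sec:scheme} is effective, and (1) is
  Lemma~\ref{lem:geometry}. If $M$ is mortal, then $U$ is affine by
  Proposition~\ref{prop:mortal}, and hence so is $U_R$. If $U_R$ is
  affine, then so is $U_k$ for a residue field $k$ of $R$, and $M$ is
  mortal by Proposition~\ref{prop:immortal}. The remaining claims
  follow from Theorem~\ref{thm:hooper}.
\end{proof}

\begin{corollary}\label{cor:algebra}
  Let $k$ be $\Q$ or $\mathbb F_p$. Given a finitely presented
  $k$-algebra $B$ and $f,g\in B$, no algorithm can do any of the
  following:
  \begin{enumerate}
  \item decide whether $(fg)^N\in\langle f^{N+1},g^{N+1}\rangle$ for
    some $N$;
  \item output, on every input, a number that bounds the least such $N$
    if there is one;
  \item decide whether the local cohomology module
    $H^2_{\langle f,g\rangle}(B)$ vanishes;
  \item compute the coherent cohomological dimension of $D(f,g)$.
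  \end{enumerate}
  This remains true for presentations with a suitable fixed number of
  generators and relations.
\end{corollary}

\begin{proof}
  We have $H^2_{\langle f,g\rangle}(B)\cong H^1(D(f,g),\Ofun)$. So (1),
  (3) and (4) follow from Theorem~\ref{thm:main} and
  Lemma~\ref{lem:criteria}. As ideal membership in $B$ is decidable, an
  algorithm for (2) would give one for (1). The numbers of generators
  and relations in our construction do not depend on $M$.
\end{proof}

\begin{remark}
  Condition (3) of Lemma~\ref{lem:criteria} expresses the affineness of
  $D(f,g)$, for a finitely presented $\Q$-algebra, as a $\Sigma_1$
  statement of arithmetic. The affine instances can therefore be
  enumerated, and by Theorem~\ref{thm:main} the non-affine ones cannot.
  Consider a recursively axiomatized foundation that proves exactly the
  true $\Sigma_1$ statements. Then there is a smooth variety over $\Q$
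  that is not affine, but cannot be proved not to be. If the foundation
  also has the disjunction property, as one expects of a constructive
  one, it cannot prove that every such $D(f,g)$ is either affine or not
  affine. Indeed, a search through proofs would then decide each
  instance.
\end{remark}

\section{Conclusion}

We have shown that affineness is undecidable for schemes of finite
presentation, in every characteristic and in a fixed dimension. The
schemes we used are smooth and are glued from only two affine pieces.
For constructive algebraic geometry this settles the logical status of
one of the basic definitions. Affineness of such a scheme always has a
finite certificate, but it cannot be the subject of a case distinction,
and the size of the certificate has no computable bound.

We made no attempt to keep the dimension small, and the number $71838$
has no significance. It would be interesting to know the least
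dimension in which the problem is undecidable, and in particular what
happens for threefolds. Our argument says nothing about this. Finally,
the passage from recurrences to schemes in Section~\ref{sec:scheme}
used very little about the particular recurrences. One might hope that
other choices lead to further examples of quasi-affine schemes with
unexpected behaviour.

\begin{thebibliography}{BBK{\textsuperscript{+}}01}

\bibitem[BBK{\textsuperscript{+}}01]{BBKPT}
V.~D. Blondel, O.~Bournez, P.~Koiran, C.~H. Papadimitriou, and J.~N. Tsitsiklis.
Deciding stability and mortality of piecewise affine dynamical systems.
\emph{Theoret. Comput. Sci.}, 255:687--696, 2001.

\bibitem[Ben02]{Benedetto}
R.~L. Benedetto.
Examples of wandering domains in $p$-adic polynomial dynamics.
\emph{C. R. Math. Acad. Sci. Paris}, 335:615--620, 2002.

\bibitem[Bre03]{BrennerProj}
H.~Brenner.
Tight closure and projective bundles.
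\emph{J. Algebra}, 265:45--78, 2003.

\bibitem[Bre09]{BrennerForcing}
H.~Brenner.
Forcing algebras, syzygy bundles, and tight closure.
arXiv:0901.3051, 2009.

\bibitem[CLS09]{CLS}
T.~Coquand, H.~Lombardi, and P.~Schuster.
Spectral schemes as ringed lattices.
\emph{Ann. Math. Artif. Intell.}, 56:339--360, 2009.

\bibitem[DK07]{DerksenKemper}
H.~Derksen and G.~Kemper.
Computing invariants of algebraic group actions in arbitrary characteristic.
arXiv:0704.2594, 2007.

\bibitem[Har77]{Hartshorne}
R.~Hartshorne.
\emph{Algebraic Geometry}.
Graduate Texts in Mathematics 52. Springer, 1977.

\bibitem[Hir73]{Hirzebruch}
F.~Hirzebruch.
Hilbert modular surfaces.
\emph{Enseign. Math.}, 19:183--281, 1973.

\bibitem[Hoc94]{Hochster}
M.~Hochster.
Solid closure.
\emph{Contemp. Math.}, 159:103--172, 1994.

\bibitem[Hoo66]{Hooper}
P.~K. Hooper.
The undecidability of the Turing machine immortality problem.
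\emph{J. Symbolic Logic}, 31:219--234, 1966.

\bibitem[Kap42]{Kaplansky}
I.~Kaplansky.
Maximal fields with valuations.
\emph{Duke Math. J.}, 9:303--321, 1942.

\bibitem[Moo90]{Moore}
C.~Moore.
Unpredictability and undecidability in dynamical systems.
\emph{Phys. Rev. Lett.}, 64:2354--2357, 1990.

\bibitem[Poo93]{PoonenHahn}
B.~Poonen.
Maximally complete fields.
\emph{Enseign. Math.}, 39:87--106, 1993.

\bibitem[Poo12]{PoonenSampler}
B.~Poonen.
Undecidable problems: a sampler.
arXiv:1204.0299, 2012.

\bibitem[Ros60]{Rossi}
H.~Rossi.
The local maximum modulus principle.
\emph{Ann. of Math.}, 72:1--11, 1960.

\bibitem[Wal99]{Walther}
U.~Walther.
Algorithmic computation of local cohomology modules and the local
cohomological dimension of algebraic varieties.
\emph{J. Pure Appl. Algebra}, 139:303--321, 1999.

\bibitem[Zeu24]{Zeuner}
M.~Zeuner.
Univalent foundations of constructive algebraic geometry.
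arXiv:2407.17362, 2024.

\end{thebibliography}
\end{document}
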